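\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathbb H_2}
\newcommand\cA{\mathcal A}
\newcommand\cK{\mathcal K}
\newcommand\cP{\mathcal P}
\newcommand\eps{\varepsilon}
\newcommand\pair[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Rationally connected moduli spaces of Kummer surfaces]{Rationally connected moduli spaces of Kummer surfaces of prime level}
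\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the primes $p$ for which the moduli space of Kummer surfaces of $(1,p)$-polarized abelian surfaces is rationally connected: they are the primes $p\leq163$ and $p=179$, $181$, $191$, $193$, $199$, $211$, $229$, $241$.
For all other primes the space is not uniruled, and for $p=167$ and $173$ we show that its Kodaira dimension is zero.
We also prove that the Fricke quotient of the paramodular threefold is uniruled for every level $t\leq121$, and this bound is sharp.
The proofs restrict pluricanonical forms to a boundary divisor, where the vanishing forced by reflections and by the other boundary divisors contradicts a weighted valence estimate.
\end{abstract}
\maketitle

\section{Introduction}

Let $t$ be a positive integer and let $\Gamma_t\subset\Sp_4(\Q)$ be the paramodular group of level $t$.
It acts on the Siegel upper half space $\HH$, and $\cA_t=\Gamma_t\backslash\HH$ is the moduli space of $(1,t)$-polarized abelian surfaces.
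Adjoining the Fricke involution gives a group $\Gamma_t^+$, and adjoining all Atkin--Lehner involutions gives a group $\Gamma_t^*$.
We obtain finite surjective maps
$$
\cA_t\longrightarrow\cA_t^+=\Gamma_t^+\backslash\HH\longrightarrow\cK_t=\Gamma_t^*\backslash\HH .
$$
Gritsenko and Hulek identified $\cK_t$ with the moduli space of Kummer surfaces of $(1,t)$-polarized abelian surfaces, and $\cA_t^+$ with the moduli space of K3 surfaces polarized by the rank $17$ lattice $\langle2t\rangle\oplus2E_8(-1)$ \cite[Theorem~1.5 and Proposition~1.4]{GH98}.
For a prime $p$ one has $\cK_p=\cA_p^+$.
Birational properties of these threefolds always refer to a smooth projective model.

Gritsenko \cite{Gri} proved that $\cA_t$ has positive geometric genus for all but twenty values of $t$, the largest being $36$.
The quotients behave differently, because their branch divisors are much larger.
Canonical forms on them were first constructed by Gritsenko, Poor and Yuen \cite{GPY}, whose examples include $\cA_{122}^+$, $\cK_{167}$ and $\cK_{173}$.
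In view of the size of these levels, Gritsenko and Wang expected a long list of rational or unirational spaces $\cK_t$ \cite[Introduction]{GW}.

For prime level the candidates are known.
Put
$$
\cP=\{p\text{ prime}:p\leq163\}\cup\{179,181,191,193,199,211,229,241\},
$$
a set of $46$ primes.
Ibukiyama \cite{Ibu} proved that $\Gamma_p^+$ has no non-zero cusp form of weight three if and only if $p\in\cP$.
By Freitag's extension theorem \cite{Fre}, such a cusp form defines a canonical form on every smooth projective model.
Thus $\cK_p$ has positive geometric genus for $p\notin\cP$.

Much less was known in the other direction.
The space $\cA_t$, and hence $\cK_t$, is unirational for $t\leq12$ and $t=14,16,18,20$; see the work of Gross and Popescu \cite{GP11,GP} and the references there.
Uniruledness was proved for $\cK_{21}$ by Gritsenko and Hulek \cite{GH14} and for $\cK_{13}$ by Barros \cite{Bar}.
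As far as we know, no prime $p>13$ in $\cP$ had been treated.
Our main result decides all of them.

\begin{theoremA}
For a prime $p$ the following conditions are equivalent:
\begin{enumerate}
\item $\cK_p$ is rationally connected;
\item $\cK_p$ is uniruled;
\item $\cK_p$ has geometric genus zero;
\item $p\in\cP$.
\end{enumerate}
\end{theoremA}

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are standard, and $(3)\Rightarrow(4)$ follows from Ibukiyama's theorem.
The new assertion is $(4)\Rightarrow(1)$.
It establishes the expectation of Gritsenko and Wang in prime level, with rational connectedness in place of unirationality and with the longest possible list.
We do not prove unirationality.

Theorem~A is a genus two counterpart of Ogg's observation that the Fricke quotient of $X_0(p)$ is rational exactly when all supersingular $j$-invariants lie in $\mathbb F_p$ \cite{Ogg}.
Indeed, let $H$ and $T$ be the class number and the type number of the non-principal genus of binary quaternion hermitian lattices of discriminant $p$.
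The supersingular locus in the moduli space of principally polarized abelian surfaces in characteristic $p$ has $H$ irreducible components \cite{KO}, of which $2T-H$ are defined over $\mathbb F_p$ \cite{Ibu18}.
The space of cusp forms of weight three for $\Gamma_p^+$ has dimension $H-T$ \cite{Ibu}.
So $\cK_p$ is rationally connected exactly when all these components are defined over $\mathbb F_p$.

Our estimates also apply to composite levels, where they locate the first Fricke quotient that is not uniruled.

\begin{theoremB}
The threefolds $\cA_t^+$ and $\cK_t$ are uniruled for every $t\leq121$.
Consequently, $122$ is the smallest level for which $\cA_t^+$ is not uniruled.
\end{theoremB}

At the first two primes outside $\cP$ the estimates become equalities, and we obtain all plurigenera.

\begin{theoremC}
All plurigenera of $\cK_{167}$ and of $\cK_{173}$ equal $1$.
In particular, these threefolds have Kodaira dimension zero.
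\end{theoremC}

The proofs concern the leading Fourier--Jacobi coefficient of a pluricanonical form.
The use of this coefficient together with the symmetries of the Fourier expansion goes back to Aoki \cite{Aok}; see \cite{BPY} for paramodular groups.
We attach to every rational number $x$ either a reflection in $\Gamma_t^+$ or a toroidal boundary divisor.
Vanishing along the mirror or the divisor bounds from below the order function of Gritsenko, Skoruppa and Zagier \cite{GSZ} at $x$.
The valence formula bounds the mean of this function from above.
A weighted sum over the seventeen Farey fractions of order ten in $[0,1/2]$ shows that the two bounds are incompatible.

The estimates are proved in Sections~\ref{sec:fourier} and~\ref{sec:valence}.
Sections~\ref{sec:uniruled}, \ref{sec:rc} and~\ref{sec:zero} contain the proofs of Theorems~B, A and~C, respectively.

\section{Fourier coefficients and vanishing estimates}\label{sec:fourier}

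Fix $t\geq1$, put $\Gamma=\Gamma_t^+$, and let $Y$ be a smooth projective model of $\cA_t^+$.
We first translate the regularity of a pluricanonical form on $Y$ into inequalities for its Fourier exponents.

\subsection{Translations and reflections}

We use the realization of $\Gamma$ in \cite[Section~2]{GW}, and write
$$
Z=\begin{pmatrix}\tau&z\\z&\omega\end{pmatrix}\in\HH,\qquad dZ=d\tau\wedge dz\wedge d\omega,\qquad e(x)=\exp(2\pi\sqrt{-1}\,x).
$$
The group $\Gamma$ contains the integral Jacobi group.
It contains the translations by the lattice $\Lambda$ of matrices
$$
X=[c,b,a]:=\begin{pmatrix}c&b\\b&a/t\end{pmatrix},\qquad a,b,c\in\Z .
$$
It also contains the maps $Z\mapsto UZU^{\top}$ for $U\in G$, where $G$ is generated by
$$
W=\frac1{\sqrt t}\begin{pmatrix}0&t\\1&0\end{pmatrix}
$$
and the matrices in $\GL_2(\Z)$ whose upper right entry is divisible by $t$.

With respect to the pairing $\pair TZ=\operatorname{tr}(TZ)$, the dual lattice of $\Lambda$ consists of the matrices
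$$
T=(n,r,l):=\begin{pmatrix}n&r/2\\r/2&tl\end{pmatrix},\qquad n,r,l\in\Z .
$$
We call $l$ the \emph{index} of $T$.
Put $Q_T(x)=n+rx+tlx^2$ and $N(X)=ac-tb^2$.
Then $\pair TX=nc+rb+la$, and for $c\neq0$ we have
\begin{equation}\label{eq:identity}
c^2Q_T(b/c)=c\pair TX-lN(X).
\end{equation}
A $\Lambda$-invariant holomorphic function on $\HH$ has an expansion $F=\sum_Tf(T)e(\pair TZ)$.
Its \emph{support} is the set of $T$ with $f(T)\neq0$.

We call $X\in\Lambda$ a \emph{boundary vector} if it is primitive and positive semidefinite, and a \emph{root} if $N(X)=-1$ and $c>0$.
To both kinds of vectors we attach complex manifolds, called their \emph{charts}.

Let $X$ be a boundary vector.
Extend $X_1=X$ to a basis $X_1,X_2,X_3$ of $\Lambda$, write $Z=\sum z_iX_i$, and put $q_i=e(z_i)$.
Since $X$ is semidefinite, $\HH/\Lambda$ contains a set $\Delta^*\times P$, where $\Delta^*$ is a small punctured disc in the variable $q_1$ and $P$ is a product of two annuli in $q_2,q_3$.
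The chart of $X$ is $\Delta\times P$.

Let $X$ be a root.
Put $R=(a,-2tb,c)$ and $\ell(Z)=\pair RZ$, so that $\ell(X)=-2$.
Direct multiplication gives
$$
Z+\ell(Z)X=UZU^{\top},\quad\text{where}\quad
U=\frac1{\sqrt t}\begin{pmatrix}-tb&tc\\-a&tb\end{pmatrix}=\begin{pmatrix}c&-tb\\b&-a\end{pmatrix}W\in G.
$$
Hence for every $j\in\Z$ the group $\Gamma$ contains the reflection
$$
\sigma_j(Z)=Z+(\ell(Z)-j)X .
$$
Its mirror $\{\ell=j\}$ meets $\HH$, because $\det R=-t<0$.
The charts of $X$ are the quotients $\HH/\langle\sigma_j\rangle$.
They are smooth, with coordinates given by $(\ell-j)^2$ and two linear forms vanishing at $X$.

\begin{lemma}\label{lem:charts}
A holomorphic section of a tensor power of $\Omega^1_Y$ pulls back to a holomorphic tensor on $\HH$ and on every chart.
\end{lemma}

\begin{proof}
Each of these manifolds maps holomorphically to the Satake compactification of $\cA_t^+$.
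This needs an argument only for $\Delta\times P$.
Choose a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index.
Locally on $P$, and after extracting a root of $q_1$, the map from $\Delta^*\times P$ lifts to $\Gamma'\backslash\HH$.
The lift extends across $q_1=0$ to the Satake compactification by Borel's theorem \cite[Theorem~A]{Bor}, and therefore so does the original map.

These maps are generically local isomorphisms, so they induce meromorphic maps to $Y$.
The latter are holomorphic outside sets of codimension two, and the pulled back tensors extend by Hartogs' theorem.
\end{proof}

We say that a $\Lambda$-invariant holomorphic function $F$ is \emph{$k$-regular at $X$} if $F\,(dZ)^k$ defines a holomorphic $k$-canonical form on the charts of $X$.
The next lemma expresses two familiar conditions in terms of the support: vanishing along the toroidal boundary \cite[Chapter~IV]{AMRT} and vanishing along the ramification divisor \cite{GHS07}.

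\begin{lemma}\label{lem:support}
Let $F$ be $k$-regular at $X$, and let $T\in\supp F$.
Assume either that $X$ is a boundary vector, or that $X$ is a root and $T$ has the smallest index in $\supp F$.
Then $\pair TX\geq k$.
\end{lemma}

\begin{proof}
In the first case, $dZ$ is a constant multiple of $dq_1\wedge dq_2\wedge dq_3/(q_1q_2q_3)$.
Thus $F$ is divisible by $q_1^k$ on $\Delta\times P$.
The exponent of $q_1$ in $e(\pair TZ)$ is $\pair TX$, which gives the assertion.

In the second case, $F\circ\sigma_j=(-1)^kF$, and $F$ vanishes to order at least $k$ along $\{\ell=j\}$ for all $j$.
Hence $F=(1-e(\ell))^kF'$ with $F'$ holomorphic and $\Lambda$-invariant.
Consider
$$
\pi(u)=\sum_{i\in\Z}f(T+iR)u^i .
$$
We have $\pi(u)=(1-u)^k\pi'(u)$, where $\pi'$ is the analogous series for $F'$.
The series $\pi'$ converges near $|u|=1$, because $\{\ell=0\}$ meets $\HH$.
So $\pi$ vanishes to order at least $k$ at $u=1$.

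Since $R$ has index $c>0$, only terms with $i\geq0$ occur in $\pi$.
Put $s=\pair TX$.
The symmetry under $\sigma_0$ exchanges $T+iR$ and $T+(s-i)R$, so only terms with $i\leq s$ occur.
Thus $\pi$ is a non-zero polynomial of degree at most $s$, and $s\geq k$.
\end{proof}

\subsection{The leading Fourier--Jacobi coefficient}

Jacobi forms will be holomorphic and for the full Jacobi group, as in \cite{EZ}.
For a non-zero Jacobi form $\phi=\sum f(n,r)e(n\tau+rz)$ of index $M>0$, the order function of \cite{GSZ} is
$$
\ord(\phi,x)=\min\{n+rx+Mx^2:f(n,r)\neq0\},\qquad x\in\R .
$$
Locally this is a minimum over a finite set.
The function is continuous, even and $1$-periodic, and $\ord(\phi,x)-Mx^2$ is concave.

For a reduced fraction $b/c$ with $c\geq1$, define $\eps=\eps(b/c)$ by
$$
\eps\equiv1-tb^2\pmod c,\qquad0\leq\eps\leq c-1,
$$
and put
$$
X_{b/c}=[\,c,\ b,\ (tb^2+\eps-1)/c\,].
$$
Then $N(X_{b/c})=\eps-1$.
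So $X_{b/c}$ is a root if $\eps=0$ and a boundary vector otherwise.
It is positive definite if $\eps\geq2$.

Let $k\geq1$.
A non-zero Jacobi form $\phi$ of index $tm$ is called \emph{$k$-admissible} if $m\geq k$ and all reduced fractions $b/c$ satisfy
\begin{align}
c^2\ord(\phi,b/c)&\geq m+ck-\eps(b/c)\,m,\label{eq:adm1}\\
c^2\ord(\phi,b/c)&\geq m\qquad\text{if }\gcd(c,t)=1.\label{eq:adm2}
\end{align}

\begin{proposition}\label{prop:admissible}
Let $F\,(dZ)^k$ be the pullback of a non-zero element of $H^0(Y,kK_Y)$.
Then the first non-zero Fourier--Jacobi coefficient of $F$ is a $k$-admissible Jacobi form of weight $3k$.
\end{proposition}

\begin{proof}
The function $F$ is a modular form of weight $3k$ for $\Gamma$.
By Lemma~\ref{lem:charts} it is $k$-regular at all roots and boundary vectors.
Let $m$ be the smallest index in its support.
Lemma~\ref{lem:support} for $X=[0,0,1]$ gives $m\geq k$.
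The coefficient of $e(tm\omega)$ in $F$ is a Jacobi form of weight $3k$ and index $tm$.

Let $T\in\supp F$ have index $m$.
Lemma~\ref{lem:support} gives $\pair T{X_{b/c}}\geq k$, and \eqref{eq:adm1} follows from \eqref{eq:identity}.
If $\gcd(c,t)=1$, choose integers $b',c'$ with $cc'-tbb'=1$ and put
$$
U=\begin{pmatrix}c&tb'\\b&c'\end{pmatrix}W\in G.
$$
The second column of $U$ is $\sqrt t\,(c,b)^{\top}$.
So $U^{\top}TU$ is an element of $\supp F$ of index $c^2Q_T(b/c)$, which proves \eqref{eq:adm2}.
\end{proof}

\section{A weighted valence estimate}\label{sec:valence}

We now bound the order function from above by specializing at torsion points.
This device is classical \cite[Theorem~1.3]{EZ}; for other bounds on the vanishing of Jacobi forms at infinity, see \cite{LW}.
Let $\Pi_c$ be the set of elements of exact order $c$ in $(\Q/\Z)^2$, and let $J(c)=|\Pi_c|$.

\begin{lemma}\label{lem:torsion}
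Let $\phi\neq0$ be a Jacobi form of weight $w$ and index $M>0$.
There are integers $j_c\geq0$, for $c\geq1$, such that
\begin{equation}\label{eq:torsion}
\sum_{c\geq1}J(c)j_c\leq2M,\qquad
w+j_c\geq\frac{12}{J(c)}\sum_{(\alpha,\beta)\in\Pi_c}\ord(\phi,\alpha).
\end{equation}
Moreover,
\begin{equation}\label{eq:integral}
w\geq24\int_0^{1/2}\ord(\phi,x)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
For $(\alpha,\beta)\in\Q^2$ put
$$
\phi_{\alpha,\beta}(\tau,z)=e\bigl(M(\alpha^2\tau+2\alpha z)\bigr)\,\phi(\tau,z+\alpha\tau+\beta).
$$
Up to roots of unity, this function depends only on $(\alpha,\beta)$ modulo $\Z^2$, and the slash action of $\gamma\in\SL_2(\Z)$ takes it to $\phi_{(\alpha,\beta)\gamma}$ \cite[Section~1]{EZ}.
Since $\SL_2(\Z)$ is transitive on $\Pi_c$, the functions indexed by $\Pi_c$ all vanish to the same order $j_c$ along $z=0$.
For general $\tau$, the function $\phi(\tau,\cdot)$ has $2M$ zeros modulo $\Z\tau+\Z$ \cite[Theorem~1.2]{EZ}.
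This gives the first inequality.

Let $\psi_{\alpha,\beta}(\tau)$ be the coefficient of $z^{j_c}$ in $\phi_{\alpha,\beta}$.
Its order at infinity is at least $\ord(\phi,\alpha)$.
The product of these coefficients over $\Pi_c$ is a non-zero modular form of weight $J(c)(w+j_c)$ for $\SL_2(\Z)$, with a character of finite order.
The valence formula gives the second inequality.

Finally, $j_c=0$ for all large primes $c$, and then
$$
w\geq\frac{12}{c^2-1}\Bigl(c\sum_{b=0}^{c-1}\ord(\phi,b/c)-\ord(\phi,0)\Bigr).
$$
The right-hand side tends to $12\int_0^1\ord(\phi,x)\,dx$.
As the integrand is even and periodic, we obtain \eqref{eq:integral}.
\end{proof}

Consider a partition $0=x_0<x_1<\dots<x_s=1/2$ by reduced fractions $x_i=b_i/c_i$.
With $x_{-1}=0$ and $x_{s+1}=1/2$, put
$$
u_i=\frac{12(x_{i+1}-x_{i-1})}{c_i^2},\qquad\eps_i=\eps(x_i),
$$
and define
\begin{equation}\label{eq:AB}
A=\sum_{i=0}^su_ic_i,\qquad
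B=\sum_{i=0}^su_i(1-\eps_i)-4t\sum_{i=1}^s(x_i-x_{i-1})^3 .
\end{equation}

\begin{proposition}[Weighted valence estimate]\label{prop:weighted}
Let $\phi$ be a $k$-admissible Jacobi form of weight $w$ and index $tm$.
Let $I$ be a set of nodes of the partition whose denominators are prime to $t$.
Then
$$
w\geq\Bigl(A-\sum_{x_i\in I}u_ic_i\Bigr)k+\Bigl(B+\sum_{x_i\in I}u_i\eps_i\Bigr)m .
$$
In particular, $w\geq Ak+Bm$.
\end{proposition}

\begin{proof}
Put $y_i=m/c_i^2$ for $x_i\in I$, and $y_i=(m+c_ik-\eps_im)/c_i^2$ otherwise.
Let $g$ be the function which takes the value $y_i$ at $x_i$ and is a quadratic polynomial with leading coefficient $tm$ on each interval of the partition.
Admissibility gives $\ord(\phi,x)\geq g(x)$ at the nodes.
By the concavity of $\ord(\phi,x)-tmx^2$, the same holds on all of $[0,1/2]$.
With $h_i=x_i-x_{i-1}$, inequality \eqref{eq:integral} now yields
$$
w\geq24\int_0^{1/2}g(x)\,dx=\sum_{i=1}^s\bigl(12h_i(y_{i-1}+y_i)-4tmh_i^3\bigr)
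=\sum_{i=0}^su_ic_i^2y_i-4tm\sum_{i=1}^sh_i^3 .
$$
Substituting the values $y_i$ gives the assertion.
\end{proof}

\section{The uniruled levels}\label{sec:uniruled}

One partition suffices for all the levels that we need.
It consists of the fractions in $[0,1/2]$ with denominator at most ten, and we call it the \emph{Farey partition}.
Its nodes and weights are as follows.
$$
\renewcommand\arraystretch{1.4}
\begin{array}{c|ccccccccccccccccc}
x_i&0&\frac1{10}&\frac19&\frac18&\frac17&\frac16&\frac15&\frac29&\frac14&\frac27&\frac3{10}&\frac13&\frac38&\frac25&\frac37&\frac49&\frac12\\
\hline
u_i&\frac65&\frac1{75}&\frac1{270}&\frac1{168}&\frac1{98}&\frac2{105}&\frac2{75}&\frac1{135}&\frac1{21}&\frac3{245}&\frac1{175}&\frac1{10}&\frac1{80}&\frac9{350}&\frac8{735}&\frac2{189}&\frac16
\end{array}
$$
Summation gives
$$
A=\frac{19}6,\qquad\sum u_i=\frac{725}{432},\qquad4\sum(x_i-x_{i-1})^3=\frac{443}{75600}.
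$$
Writing $B_t$ for the constant $B$ of this partition, we get
\begin{equation}\label{eq:Bt}
75600\,B_t=126875-443t-E_t,\qquad E_t=75600\sum u_i\eps_i .
\end{equation}
The number $\eps_i$ depends only on $t$ modulo $c_i$.
Grouping the nodes by their denominators expresses $E_t$ as a sum of four terms, listed in Table~\ref{tab:E}.

\begin{table}[ht]
\centering\small
\caption{The four contributions to $E_t$, according to the residue of $t$.}\label{tab:E}
\setlength{\tabcolsep}{4pt}
\begin{tabular}{llrrrrrrrrr}
\toprule
Denominators&Residue&0&1&2&3&4&5&6&7&8\\
\midrule
$2,4,8$&mod $8$&17595&0&33165&15570&23175&5580&27585&9990&\\
\midrule
$3,6,9$&mod $9$, $t$ odd&14960&5760&25360&24800&3360&25480&19880&5640&27760\\
&mod $9$, $t$ even&10640&10080&29680&20480&7680&29800&15560&9960&32080\\
\midrule
$5,10$&mod $5$, $t$ odd&12600&4752&21384&23616&6048&&&&\\
&mod $5$, $t$ even&5400&11952&24264&20736&13248&&&&\\
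\midrule
$7$&mod $7$&2520&8640&7920&8280&8640&8280&8640&&\\
\bottomrule
\end{tabular}
\end{table}

For example, $E_{241}=0+5640+4752+8280=18672$, so that $B_{241}=1440/75600=4/210$.

\begin{proposition}\label{prop:weight}
Assume that $t\leq121$ or $t\in\cP$.
Then for every $k\geq1$, every $k$-admissible Jacobi form has weight $w>3k$.
\end{proposition}

\begin{proof}
If $B_t\geq0$, then Proposition~\ref{prop:weighted} gives $w\geq19k/6>3k$.
Taking the largest available entries of Table~\ref{tab:E}, we find $E_t\leq75586$ for odd $t$ and $E_t\leq98149$ for even $t$.
By \eqref{eq:Bt}, we have $B_t>0$ for odd $t\leq115$ and for even $t\leq64$.
The values of $B_t$ at the remaining levels follow from \eqref{eq:Bt} and Table~\ref{tab:E}, and are given in Table~\ref{tab:B}.

\begin{table}[ht]
\centering\small
\caption{The constants $B_t$ at the remaining levels.}\label{tab:B}
\begin{tabular}{crrrrrrrrrrrr}
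\toprule
$t$&66&68&70&72&74&76&78&80&82&84&86&88\\
$210B_t$&66&41&140&96&26&116&55&78&41&84&32&86\\
\midrule
$t$&90&92&94&96&98&100&102&104&106&108&110&112\\
$210B_t$&81&1&79&86&$-14$&100&2&32&45&45&20&70\\
\midrule
$t$&114&116&117&118&119&120&121&127&131&137&139&149\\
$210B_t$&18&$-1$&69&21&84&60&159&69&41&30&88&44\\
\midrule
$t$&151&157&163&179&181&191&193&199&211&229&241&\\
$210B_t$&86&52&5&$-29$&61&$-16$&16&24&3&6&4&\\
\bottomrule
\end{tabular}
\end{table}

Only four values are negative.
For these we apply Proposition~\ref{prop:weighted} with a non-empty set $I$.

For $t=98$ and $t=116$, take $I=\{4/9\}$.
Here $\eps(4/9)=8$, and
$$
w\geq\Bigl(\frac{19}6-\frac2{21}\Bigr)k+\Bigl(-\frac{14}{210}+\frac{16}{189}\Bigr)m=\frac{43}{14}k+\frac{17}{945}m>3k .
$$
For $t=191$, take $I=\{1/9,1/7\}$.
Here $\eps(1/9)=8$ and $\eps(1/7)=6$, and
$$
w\geq\Bigl(\frac{19}6-\frac1{30}-\frac1{14}\Bigr)k+\Bigl(-\frac{16}{210}+\frac8{270}+\frac6{98}\Bigr)m=\frac{643}{210}k+\frac{97}{6615}m>3k .
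$$
For $t=179$, take $I=\{2/7,4/9\}$.
Here $\eps(2/7)=6$ and $\eps(4/9)=8$, and
$$
w\geq\Bigl(\frac{19}6-\frac3{35}-\frac2{21}\Bigr)k+\Bigl(-\frac{29}{210}+\frac{18}{245}+\frac{16}{189}\Bigr)m=\frac{209}{70}k+\frac{53}{2646}m .
$$
Since $m\geq k$, this is at least $(3+\frac{38}{6615})k$.
\end{proof}

\begin{proposition}\label{prop:uniruled}
If $t\leq121$ or $t\in\cP$, then $\cA_t^+$ and $\cK_t$ are uniruled.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:admissible} and~\ref{prop:weight}, we have $H^0(Y,kK_Y)=0$ for all $k\geq1$.
A smooth projective complex threefold with this property is uniruled, by the theorems of Mori and Miyaoka \cite{Mor,Miy}.
Uniruledness passes to the finite quotient $\cK_t$.
\end{proof}

Since $\Gamma_{122}^+$ has a non-zero cusp form of weight three \cite{GPY}, the threefold $\cA_{122}^+$ is not uniruled.
This proves Theorem~B.

\section{Rational connectedness}\label{sec:rc}

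In this section $t=p$ is prime.
To pass from uniruledness to rational connectedness, we must exclude dominant rational maps from $Y$ to curves and surfaces which are not uniruled.
Curves are excluded by the following standard fact.

\begin{lemma}\label{lem:q}
We have $H^0(Y,\Omega_Y^1)=0$.
\end{lemma}

\begin{proof}
A holomorphic one-form on $Y$ is closed, so its pullback to $\HH$ is $dh$ for a holomorphic function $h$.
The map $\gamma\mapsto h\circ\gamma-h$ is a homomorphism $\Gamma\to\C$.
It is zero, because lattices in $\Sp_4(\R)$ have property~(T) and hence finite abelianization \cite{BHV}.
Thus $h$ is $\Gamma$-invariant, and it is constant by the Koecher principle.
\end{proof}

\subsection{Bicanonical forms pulled back from a surface}

A map to a surface produces a vector valued modular form.
We show that one component of its leading coefficient retains most of the properties in Proposition~\ref{prop:admissible}.

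\begin{proposition}\label{prop:surface}
Suppose that there is a dominant rational map from $Y$ to a smooth projective surface $S$ with $H^0(S,2K_S)\neq0$.
Then there is a non-zero Jacobi form $\phi$ of index $pm$, with $m\geq2$, for which one of the following holds:
\begin{enumerate}
\item $\phi$ has weight $4$ or $6$ and is $2$-admissible;
\item $\phi$ has weight $2$, satisfies \eqref{eq:adm2}, and satisfies \eqref{eq:adm1} with $k=2$ whenever $\eps(b/c)\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\theta_1=dz\wedge d\omega$, $\theta_2=d\omega\wedge d\tau$ and $\theta_3=d\tau\wedge dz$, and write $\partial_1,\partial_2,\partial_3$ for the derivatives with respect to $\tau,z,\omega$.
A non-zero bicanonical form on $S$ pulls back to a holomorphic section of $\operatorname{Sym}^2\Omega_Y^2$, and then to a non-zero $\Gamma$-invariant tensor
$$
\eta=\sum_{i,j}F_{ij}\,\theta_i\theta_j
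$$
on $\HH$.
The symmetric matrix $F=(F_{ij})$ has a Fourier expansion with matrix coefficients $f(T)$, and its support is stable under $T\mapsto U^{\top}TU$ for $U\in G$.

On a dense open set, $\eta$ is locally the square of a two-form pulled back from $S$, and such a form is closed.
So locally $F_{ij}=v_iv_j$ with $\sum_i\partial_iv_i=0$.
It follows that on all of $\HH$
\begin{equation}\label{eq:closed}
\operatorname{rank}F\leq1,\qquad
2F_{jj}\sum_i\partial_iF_{ij}-\sum_iF_{ij}\,\partial_iF_{jj}=0\quad(j=1,2,3).
\end{equation}

For a linear form $y=y_1\tau+y_2z+y_3\omega$, put $F_y=\sum y_iy_jF_{ij}$.
The tensor $F_y\,(dZ)^2$ is obtained by wedging both factors of $\eta$ with $dy$.
If $X$ is a root or a boundary vector and $y(X)=0$, then $dy$ is a holomorphic one-form on the charts of $X$.
Hence Lemma~\ref{lem:charts} shows that
\begin{equation}\label{eq:Fy}
F_y\text{ is $2$-regular at $X$ whenever }y(X)=0 .
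\end{equation}

\emph{The leading coefficient.}
On the chart of a boundary vector $X$, the $\theta_i$ form a frame of the logarithmic two-forms, so the $F_{ij}$ are holomorphic there.
Thus $\pair TX\geq0$ for all $T\in\supp F$, and every such $T$ is positive semidefinite.
By \eqref{eq:Fy} and Lemma~\ref{lem:support}, the quadratic form $f(0)$ vanishes on infinitely many planes, so $f(0)=0$.

Let $m\geq0$ be the smallest index in $\supp F$, and let $\Phi(\tau,z)$ be the coefficient of $e(pm\omega)$ in $F$.
It has rank at most one.
Let $d$ be the smallest number with $\Phi_{dd}\not\equiv0$.
Then $\Phi_{ij}=0$ whenever $i<d$.
An element of the Jacobi group with automorphy factor $\lambda$ acts by
$$
\theta_i\longmapsto\lambda^{-i}\theta_i+(\text{a combination of the }\theta_j\text{ with }j>i),
$$
with coefficients independent of $\omega$.
Comparing coefficients of $\theta_d^2$ shows that $\phi=\Phi_{dd}$ is a Jacobi form of weight $2d$ and index $pm$.

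Suppose that $m=0$.
Applying \eqref{eq:Fy} and Lemma~\ref{lem:support} to $X=[0,0,1]$, with $y=\tau$ and $y=z$, gives $d=3$.
Then $\phi$ is a non-zero cusp form of weight $6$ for $\SL_2(\Z)$, which is impossible.
Hence $m\geq1$.
The stability of $\supp F$ under $G$ gives \eqref{eq:adm2}, exactly as in Proposition~\ref{prop:admissible}.

\emph{The estimate at $b/c$.}
Order the matrices $T=(n,r,l)$ lexicographically by $(l,Q_T(b/c),r)$.
This total order is compatible with addition.
Since $\supp F$ consists of semidefinite matrices and $m\geq1$, it has a smallest element $T$.
This element has index $m$, and $\ord(\phi,b/c)\geq Q_T(b/c)$.

The only way of writing $2T$ as a sum of two elements of $\supp F$ is $T+T$.
We take the Fourier coefficients at $2T$ in \eqref{eq:closed}.
The vanishing of the $2\times2$ minors gives $f(T)=(\xi_i\xi_j)$ for some $\xi\neq0$.
Regard $\xi$ as the symmetric matrix with coordinates $(\tau,z,\omega)=(\xi_1,\xi_2,\xi_3)$.
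The differential equations give $\xi_j^3\pair T\xi=0$ for all $j$, so $\pair T\xi=0$.

Let $X$ be a root or a boundary vector.
If $X$ is not proportional to $\xi$, choose $y$ with $y(X)=0$ and $y(\xi)\neq0$.
Then $T$ is an element of smallest index in $\supp F_y$, and Lemma~\ref{lem:support} applies.
We conclude that
$$
\text{either}\quad\pair TX\geq2,\qquad\text{or}\quad X\in\C\xi\ \text{ and }\ \pair TX=0 .
$$
For $X=[0,0,1]$ this gives $m\geq2$.
For $X=X_{b/c}$, the second alternative is impossible when $d\geq2$, because then $\xi_1=0$ while $c\neq0$.
It is also impossible when $\eps(b/c)\geq2$, because then $X$ is positive definite.
In these cases \eqref{eq:identity} gives \eqref{eq:adm1} with $k=2$.
Thus (1) holds if $d\geq2$, and (2) holds if $d=1$.
\end{proof}

\subsection{The case of weight two}

We rule out the second alternative by counting zeros at torsion points.

\begin{lemma}\label{lem:two}
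For $p\leq241$ there is no Jacobi form as in Proposition~\ref{prop:surface}\,\textup{(2)}.
\end{lemma}

\begin{proof}
Suppose that $\phi$ is such a form, and let $j_c$ be as in Lemma~\ref{lem:torsion}.
We show that $\sum J(c)j_c>2pm$, contradicting \eqref{eq:torsion}.

Let $\delta(\alpha)$ denote the denominator of $\alpha$.
Then
$$
\sum_{(\alpha,\beta)\in\Pi_c}\delta(\alpha)^{-2}=\frac{J(c)}c .
$$
Indeed, both sides are multiplicative in $c$, and both equal $c(1-q^{-2})$ when $c>1$ is a power of a prime $q$.
Hence \eqref{eq:adm2} and \eqref{eq:torsion} give
\begin{equation}\label{eq:jc}
j_c\geq\frac{12m}c-2\qquad\text{for }p\nmid c .
\end{equation}
If $p\leq5$, then $j_1\geq11m>2pm$.
If $7\leq p\leq13$, then $j_1+3j_2+8j_3\geq50m>2pm$.
So assume that $p\geq17$.
For $c=1,\dots,14$ the values of $J(c)$ are
$$
1,\ 3,\ 8,\ 12,\ 24,\ 24,\ 48,\ 48,\ 72,\ 72,\ 120,\ 96,\ 168,\ 144 .
$$
If $m\geq3$, then \eqref{eq:jc} yields
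$$
\sum_cJ(c)j_c\geq m\sum_{c=1}^{14}J(c)\Bigl(\frac{12}c-\frac23\Bigr)>485m>2pm .
$$

It remains to treat $m=2$.
Since the $j_c$ are integers, \eqref{eq:jc} shows that $j_1,\dots,j_{11}$ are at least
$$
22,\ 10,\ 6,\ 4,\ 3,\ 2,\ 2,\ 1,\ 1,\ 1,\ 1,
$$
so $\sum_{c\leq11}J(c)j_c\geq676$.

Now let $c=13$ or $14$.
For $b$ prime to $c$, let $\rho(b)$ be the least positive residue of $pb^2$ modulo $c$.
We have $c^2\ord(\phi,b/c)\geq2\rho(b)$.
For $\rho(b)=1$ this is \eqref{eq:adm2}, and otherwise it is \eqref{eq:adm1} with $\eps=c+1-\rho(b)\geq2$.
As $b$ varies, $\rho(b)$ runs twice through a coset of the squares in $(\Z/c\Z)^\times$.
Both cosets have sum $39$ for $c=13$, and both have sum $21$ for $c=14$.
Each $b/c$ is the first coordinate of $c$ elements of $\Pi_c$.
Adding the resulting gain to \eqref{eq:jc}, we obtain
$$
2+j_{13}\geq\frac{24}{13}+\frac{12}{168}\cdot\frac{2(78-12)}{13}=\frac{18}7,\qquad
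2+j_{14}\geq\frac{24}{14}+\frac{12}{144}\cdot\frac{2(42-6)}{14}=\frac{15}7 .
$$
Thus $j_{13},j_{14}\geq1$, and $\sum J(c)j_c\geq676+168+144=988>964\geq2pm$.
\end{proof}

\subsection{The classification}

\begin{proposition}\label{prop:rc}
For $p\in\cP$ the threefold $\cK_p$ is rationally connected.
\end{proposition}

\begin{proof}
Let $S$ be a smooth projective model of the base of the maximal rationally connected fibration of $Y$ \cite[Section~IV.5]{Kol}.
Proposition~\ref{prop:uniruled} gives $\dim S\leq2$.
By the theorem of Graber, Harris and Starr \cite{GrHS}, the variety $S$ is not uniruled.
By Lemma~\ref{lem:q}, it carries no non-zero holomorphic one-form.
In particular, it is not a curve.

If $S$ is a surface, then it is not rational, and Castelnuovo's criterion gives $H^0(S,2K_S)\neq0$.
So Proposition~\ref{prop:surface} applies.
Its first alternative contradicts Proposition~\ref{prop:weight} with $k=2$, and its second contradicts Lemma~\ref{lem:two}.
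Therefore $S$ is a point.
\end{proof}

This proves Theorem~A.

\section{The levels \texorpdfstring{$167$ and $173$}{167 and 173}}\label{sec:zero}

Let $t=p\in\{167,173\}$.
Table~\ref{tab:E} gives $E_{167}=65494$ and $E_{173}=62836$, so $B_p=-1/6$ in both cases.
Thus the Farey partition has $A+B=3$.
We refine it so that this equality persists and $B$ becomes positive.

For a reduced fraction $b/c$, put $\nu(b/c)=c+1-\eps(b/c)$.
This is the unique integer in $[2,c+1]$ congruent to $pb^2$ modulo $c$.
Given a partition, let $g$ be the function with values $\nu(x_i)/c_i^2$ at the nodes which is a quadratic polynomial with leading coefficient $p$ between consecutive nodes.
The computation in Proposition~\ref{prop:weighted} and the definition \eqref{eq:AB} give
\begin{equation}\label{eq:refine}
A+B=24\int_0^{1/2}g(x)\,dx,\qquad
A=12\sum_{i=1}^s(x_i-x_{i-1})\Bigl(\frac1{c_{i-1}}+\frac1{c_i}\Bigr).
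\end{equation}

\begin{lemma}\label{lem:refine}
For $p=167$ and $p=173$ there is a partition with $A+B=3$ and $B>0$.
\end{lemma}

\begin{proof}
Let $b/c<b'/c'$ be consecutive nodes of the Farey partition, so that $b'c-bc'=1$, and insert the new node $x=(b+b')/(c+c')$.
By \eqref{eq:refine}, this decreases $A$ by $12/(cc'(c+c'))$.
If $(c+c')^2g(x)=\nu(x)$, then neither $g$ nor $A+B$ changes.
This condition holds for all the insertions below, as one checks by substitution.
\begin{center}
\begin{tabular}{cclccc}
\toprule
$p$&Interval&\multicolumn{1}{c}{$g$}&New node $x$&$\nu(x)$&Decrease of $A$\\
\midrule
$167$&$[1/6,1/5]$&$167x^2-63x+6$&$2/11$&$8$&$2/55$\\
&$[1/4,2/7]$&$167x^2-93x+13$&$3/11$&$7$&$3/77$\\
&$[3/10,1/3]$&$167x^2-100x+15$&$4/13$&$7$&$2/65$\\
&$[1/3,3/8]$&$167x^2-121x+22$&$4/11$&$10$&$1/22$\\
&$[2/5,3/7]$&$167x^2-139x+29$&$5/12$&$11$&$1/35$\\
\midrule
$173$&$[0,1/10]$&$173x^2-37x+2$&$1/11$&$8$&$6/55$\\
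&$[1/3,3/8]$&$173x^2-126x+23$&$4/11$&$7$&$1/22$\\
&$[2/5,3/7]$&$173x^2-144x+30$&$5/12$&$5$&$1/35$\\
\bottomrule
\end{tabular}
\end{center}
For each prime the total decrease exceeds $0.18>1/6$.
Hence the refined partition has $A<3$ and $B=3-A>0$.
\end{proof}

\begin{proposition}
For $p=167$ and $p=173$ we have $\dim H^0(Y,kK_Y)=1$ for all $k\geq1$.
\end{proposition}

\begin{proof}
Fix a partition as in Lemma~\ref{lem:refine}.
Let $F\,(dZ)^k$ be a non-zero $k$-canonical form, with leading Fourier--Jacobi coefficient $\phi$ of index $pm$.
Propositions~\ref{prop:admissible} and~\ref{prop:weighted} give
$$
3k\geq Ak+Bm=3k+B(m-k).
$$
Since $B>0$ and $m\geq k$, we have $m=k$.
The proof of Proposition~\ref{prop:weighted} then shows that $\ord(\phi,x)\geq kg(x)$ on $[0,1/2]$.
By \eqref{eq:integral} and \eqref{eq:refine}, these two continuous functions are equal.

On the first interval of the partition, write $kg(x)=n_0+r_0x+pkx^2$.
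The pair $(n_0,r_0)$ does not depend on $F$.
On this interval $\ord(\phi,\cdot)$ is the minimum of finitely many polynomials $Q_T$ with $T\in\supp F$, so one of them equals $kg$.
In other words, the Fourier coefficient $f(n_0,r_0,k)$ of $F$ is non-zero.
This coefficient is therefore an injective linear functional on $H^0(Y,kK_Y)$, and the space has dimension at most one.

On the other hand, $\Gamma_p^+$ has a non-zero cusp form of weight three \cite{GPY}.
It defines a canonical form on $Y$, whose $k$th power is a non-zero element of $H^0(Y,kK_Y)$.
\end{proof}

This proves Theorem~C.

\end{document}
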